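\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{definition}
\newtheorem{ex}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\covol}{covol}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fz}{\mathfrak{z}}

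\title[Isomorphism testing of nilpotent groups]{Isomorphism testing of finitely generated nilpotent groups in exponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Grunewald and Segal proved in 1980 that isomorphism of finitely generated
nilpotent groups is decidable. We show that an isomorphism, and generators for
the automorphism group, can be found in singly exponential time. Exponential
time is sometimes needed just to write an isomorphism down. For ordinary
presentations with bounded class and a bounded number of generators, the test
runs in polynomial time. The main step is an exponential-time algorithm for
orbits and stabilizers in arbitrary rational representations of $\GL_n(\Z)$.
\end{abstract}

\maketitle

\section{Introduction}

Lie rings are the usual way to bring linear algebra to bear on a nilpotent
group. Mal'cev attached a rational Lie algebra to a torsion-free nilpotent
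group, Lazard attached graded Lie rings to suitable central series, and
Wilson~\cite{W} extended the latter construction to filters. Maglione~\cite{M}
found conditions on a filter of a finitely generated nilpotent group under
which every group isomorphism is a lift of a graded Lie ring isomorphism. This
suggests a test in two steps: find the isomorphisms of the Lie rings, and try
to lift them. For infinite groups, neither step is a finite search. We show
that, with a suitable Lie ring, both can be completed in singly exponential
time.

\emph{In this paper $G$ and $H$ are finitely generated nilpotent groups,
possibly with torsion, given by consistent nilpotent presentations.} Such a
presentation has generators $a_1,\dots,a_n$, a subset
$I\subseteq\{1,\dots,n\}$, and relations
\begin{align}\label{eqn:presentation}
 a_i^{-1}a_ja_i&=a_j\,a_{j+1}^{*}\cdots a_n^{*}\quad(i<j), &
 a_j^{e_j}&=a_{j+1}^{*}\cdots a_n^{*}\quad(j\notin I),
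\end{align}
where $e_j\ge1$ and the stars are integers. Put
$G_j=\langle a_j,\dots,a_n\rangle$. Consistency means that $G_j/G_{j+1}$ is
infinite for $j\in I$ and has order $e_j$ for $j\notin I$. This is the standard
input for computing with nilpotent groups; see~\cite[Chapter~9]{Sims}.

\begin{thmalpha}\label{thm:A}
Let $n,M\ge2$. Suppose the presentations of $G$ and $H$ have at most $n$
generators and exponents of absolute value at most $M$. There is a
deterministic algorithm that, in time $M^{n^{O(1)}}$, decides whether
$G\cong H$, constructs an isomorphism if there is one, and constructs
generators for $\Aut(G)$.
\end{thmalpha}

The implied constant is absolute, and there is no restriction on the class. In
particular, with exponents written in binary, the isomorphism problem for
finitely generated nilpotent groups is in $\mathsf{EXPTIME}$.

\subsection{Applications to group isomorphism}

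For finite groups there has been rapid progress on isomorphism testing,
culminating in an algorithm of Qiao and Zhang that runs in time $|G|^{O(1)}$;
see the account in~\cite{ZWZ}. Measured against the length of a
presentation~\eqref{eqn:presentation}, this is still exponential.

Much less was known for infinite groups. Grunewald and Segal~\cite{GS2} proved
decidability by a reduction to the orbit problem for arithmetic groups, which
they solved in~\cite{GS1} using the reduction theory of Borel and
Harish-Chandra. They give no bound on the running time, and we know of no
explicit bound obtained since. There are concrete tests for special families,
such as torsion-free groups of Hirsch length at most five~\cite{EE}. By
Theorem~\ref{thm:A}, the general problem has an upper bound of the same kind as
the best one known for finite nilpotent groups.

When the class and the number of generators are bounded, the word, conjugacy,
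and membership problems are known to have very low complexity~\cite{MW}. In
that setting we obtain a polynomial-time isomorphism test.

\begin{cor}\label{cor:fixed}
Fix $c$ and $d$. Isomorphism of nilpotent groups of class at most $c$, given by
arbitrary finite presentations on at most $d$ generators, can be decided in
time polynomial in the total length of the relators.
\end{cor}

\subsection{Detailed description of results}

An isomorphism of Lie rings with additive group $\Z^n$ is an element of
$\GL_n(\Z)$ that carries one vector of structure constants to another. We solve
this problem for every representation.

\begin{thmalpha}\label{thm:B}
Let $N,M\ge2$ and $n,k\le N$. Let $\rho:\GL_n\to\GL_k$ be a representation
whose entries are given as integer polynomials of degree at most $N$ in the
$g_{ij}$ and $\det(g)^{-1}$. Let $v,v'\in\Z^k$, and suppose their entries and
the coefficients of $\rho$ have absolute value at most $M$. In deterministic
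time $M^{N^{O(1)}}$ one can
\begin{enumerate}
\item[$(i)$] find $\gamma\in\GL_n(\Z)$ with $\rho(\gamma)v'=v$, or determine
that none exists, and
\item[$(ii)$] find generators for the stabilizer of $v$ in $\GL_n(\Z)$.
\end{enumerate}
\end{thmalpha}

Appending a common vector $u$ to $v$ and $v'$ replaces $\GL_n(\Z)$ by the
stabilizer of $u$. So Theorem~\ref{thm:B} also bounds the complexity of the two
main problems of~\cite{GS1} for every arithmetic group given as such a
stabilizer. For densely written input, it places in $\mathsf{EXPTIME}$ the
equivalence of integral forms of any degree, the isomorphism of rings with
additive group $\Z^n$, simultaneous conjugacy under $\GL_n(\Z)$
(cf.~\cite{EHO}), and tensor isomorphism over $\Z$ (cf.~\cite{GQSS}).

The closest quantitative results we know concern particular families, such as
quadratic forms~\cite{LM} and units of division algebras~\cite{CS}, or treat
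the dimension as a constant~\cite{MST}. In Theorem~\ref{thm:B} the stabilizer
may be disconnected and non-reductive, and the exponent of $M$ is polynomial in
the dimension.

The second step is lifting. The graded Lie ring of the lower central series is
not suited to it, because the automorphisms that lift can have infinite index
(Example~\ref{ex:graded}). We follow the outline of~\cite{GS2} and use a
lattice in the Mal'cev algebra. What is new in the next theorem is the size of
the constants.

\begin{thmalpha}\label{thm:C}
With $G,H,n,M$ as in Theorem~\ref{thm:A}, one can compute in time
$M^{n^{O(1)}}$ a positive integer $q$ and Lie rings $L(G)$ and $L(H)$, additively
free of rank at most $n$, such that
\begin{enumerate}
\item[$(i)$] $q$ and the structure constants are at most $M^{n^{O(1)}}$ in
absolute value,
\item[$(ii)$] isomorphisms among the groups $G$ and $H$ induce isomorphisms of
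their Lie rings, compatibly with composition, and
\item[$(iii)$] every automorphism of $L(G)$ congruent to the identity modulo $q$
is induced by an automorphism of $G$.
\end{enumerate}
\end{thmalpha}

Thus whether an isomorphism $L(G)\to L(H)$ lifts depends only on its residue
modulo $q$. Finally, the dependence on $M$ in Theorem~\ref{thm:A} is necessary.

\begin{thmalpha}\label{thm:D}
For arbitrarily large $M$ there are isomorphic torsion-free groups $G$ and $H$
of class $2$, presented on seven generators with exponents at most $M$ in
absolute value, such that every isomorphism $G\to H$ sends $a_1$ to an element
whose normal form has an exponent with $\Omega(M)$ binary digits.
\end{thmalpha}

\begin{remark}
Theorem~\ref{thm:D} shows that no algorithm that writes down an isomorphism in
normal form can be faster than exponential. It gives no lower bound for the
decision problem. We have not tried to make the exponents in our upper bounds
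small.
\end{remark}

\subsection{Overview}

The real solutions of $\rho(x)v'=v$ with determinant $\pm1$ form finitely many
cosets of a connected group $F$. We use real algebraic geometry to pick a
suitable point in each coset. To decide whether the coset contains an integer
matrix, we move the lattice $\Z^n$ along a path in $F$ and record the
coordinates of $v$ in a reduced basis. If the lattice never acquires a very
short vector, these coordinates are integers of controlled size, and the path
becomes a walk in a finite graph. The main task is to prove that such a path
exists, with bounds that are uniform in the dimension.

Section~\ref{sec:prelim} lists the results we quote.
Section~\ref{sec:semisimple} contains two estimates for semisimple groups, and
Section~\ref{sec:orbits} deduces Theorem~\ref{thm:B} from them. In
Section~\ref{sec:lifting} we return to nilpotent groups and prove
Theorems~\ref{thm:C} and~\ref{thm:A} and Corollary~\ref{cor:fixed}. The
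examples in Section~\ref{sec:examples} include the proof of
Theorem~\ref{thm:D}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $\|\cdot\|$ for the Euclidean norm of a vector and the
Hilbert--Schmidt norm of a matrix. For $x\in\GL_n(\R)$, let $|x|$ be the larger
of the operator norms of $x$ and $x^{-1}$. For a lattice $\Lambda$ in a
Euclidean space, $\lambda(\Lambda)$ is the length of a shortest nonzero vector,
and $\covol(\Lambda)$ is the covolume of $\Lambda$ in its real span. Every
sublattice of $\Z^n$ has covolume at least $1$.

A positive number is \emph{moderate} if it is at most $M^{N^c}$ for an absolute
constant $c$. When a hypothesis and a conclusion both use this word, the
constant in the conclusion depends only on the one in the hypothesis. We chain
only a bounded number of such statements, so all constants can be fixed in
advance and built into the algorithms. A product of $N^{O(1)}$ moderate numbers
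is moderate. A rational vector or matrix is moderate if its numerators and
denominators are moderate in absolute value. It has \emph{moderate bit length}
if the number of its binary digits is moderate, which is a much weaker
condition. A product of moderately many integer matrices of moderate bit length
again has moderate bit length.

\subsection{Lattices and real points}

By Cramer's rule, the solution space of a moderate homogeneous linear system in
$N^{O(1)}$ unknowns has a moderate integer basis. By the Hermite normal form,
if $u_1,\dots,u_r$ are independent vectors of a lattice $\Lambda$, then the
vectors of $\Lambda$ in their span have a basis $b_j=\sum_{i\le j}t_{ij}u_i$
with $|t_{ij}|\le1$. We use both facts freely.

\begin{thm}[\cite{LLL}]\label{thm:LLL}
A lattice $\Lambda$ of rank $r$ has a basis whose lengths have product at most
$2^{r^2}\covol(\Lambda)$. If $\Lambda$ is given by a rational basis, such a
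basis can be found in polynomial time.
\end{thm}

So if $r\le N^2$ and both $\covol(\Lambda)$ and $1/\lambda(\Lambda)$ are
moderate, then all vectors in such a basis have moderate norm.

\begin{thm}[{\cite[Chapters~10 and~13]{BPR}}]\label{thm:BPR}
Let $\mathcal X\subseteq\R^l$ be defined by $s$ polynomial equations and
inequalities of degree at most $d\ge2$, with integer coefficients of at most
$\tau$ bits. In time $\tau^{O(1)}(sd)^{O(l)}$ one can compute a finite subset
of $\mathcal X$ that meets every connected component. The coordinates of its
points are algebraic numbers of absolute value at most $2^{\tau d^{O(l)}}$, and
each can be approximated to within $2^{-b}$ in time $(b\tau)^{O(1)}d^{O(l)}$.
\end{thm}

\subsection{Lie algebras}\label{sec:lie}

A subalgebra of $\gl_n(\Q)$ that acts completely reducibly is the direct sum of
its derived algebra, which is semisimple, and its center, which consists of
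semisimple matrices~\cite[Chapter~III]{J}. A semisimple subalgebra of
$\gl_n(\R)$ is closed under taking adjoints $X\mapsto X^*$ for some inner
product on $\R^n$~\cite{Mos}. In that case the trace form $\tr(XY)$ is
nondegenerate on it and $X\mapsto-X^*$ is a Cartan involution. Any two Cartan
involutions are conjugate by an inner automorphism~\cite[Chapter~VI]{K}.

Let $\fg$ be a rational Lie algebra of class at most $n$, and set $D=(n!)^3$.
For $k\le n$, Dynkin's form of the Baker--Campbell--Hausdorff formula gives
\begin{equation}\label{eqn:BCH}
 \log(e^{Y_1}\cdots e^{Y_k})=\sum_iY_i+\sum_{l=2}^n\sum_{i_1,\dots,i_l}
 c_{i_1\dots i_l}(\ad Y_{i_1})\cdots(\ad Y_{i_{l-1}})Y_{i_l}.
\end{equation}
Each coefficient is a sum of at most $2^{l-1}$ terms $\pm1/(l\,j\prod r_i!)$
with $j\le l$ and $\sum r_i=l$. So it lies in $D^{-1}\Z$ and has absolute value
at most $2^n$.

\section{Semisimple groups}\label{sec:semisimple}

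In this section $n\le N$, and $\fs\subseteq\gl_n(\Q)$ is a semisimple Lie
algebra with a moderate integer basis. Let $S$ be the connected Lie subgroup of
$\GL_n(\R)$ with Lie algebra $\fs_\R$, and let $\Delta$ be the lattice of
integer matrices in $\fs$.

We first make Mostow's theorem quantitative. The proof follows the norm of an
invariant tensor along a geodesic, in the manner of Kempf and Ness~\cite{KN}.

\begin{prop}\label{prop:metric}
There is an inner product on $\R^n$ for which $\fs_\R$ is closed under
adjoints, and whose norm differs from the standard one by at most a moderate
factor.
\end{prop}

\begin{proof}
Give the space of inner products on $\R^n$ its usual complete
$\GL_n(\R)$-invariant Riemannian metric. Those for which $\fs_\R$ is closed
under adjoints form a nonempty closed subset $\mathcal C$. Choose a point of
$\mathcal C$ nearest to the standard inner product. Use it to define adjoints,
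the form $\langle X,Y\rangle=\tr(XY^*)$, and norms $\|\cdot\|_*$. Then
$\|u\|=\|e^Pu\|_*$ for all $u\in\R^n$, for some $P=P^*$. We must show that
$\exp\|P\|_*$ is moderate, and we may assume $P\ne0$.

Let $\mathfrak c$ be the centralizer of $\fs_\R$ in $\gl_n(\R)$; it too is
closed under adjoints. If $Y\in\fs_\R+\mathfrak c$ is self-adjoint, then
$e^{tY}$ normalizes $\fs_\R$, so the curve $t\mapsto\|e^{tY}\cdot\|_*$ lies in
$\mathcal C$. The geodesic to the standard inner product is
$t\mapsto\|e^{tP}\cdot\|_*$. By minimality the two curves are orthogonal, that
is, $\langle P,Y\rangle=0$. Since $P$ is also orthogonal to all skew-adjoint
matrices,
\begin{equation}\label{eqn:perp}
 P\perp\fs_\R+\mathfrak c .
\end{equation}

Let $X_1,\dots,X_r$ be an orthonormal basis of $\fs_\R$. The $X_i^*$ form the
dual basis for the trace form, so $C=\sum_i(\ad X_i^*)(\ad X_i)$ is a Casimir
operator on $\gl_n(\C)$. It commutes with $\ad\fs_\C$ and satisfies
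$\langle CY,Y\rangle=\sum_i\|[X_i,Y]\|_*^2$. Hence it is positive semidefinite
with kernel $\mathfrak c_\C$, and
$\langle CY,Y\rangle\ge\|[X,Y]\|_*^2$ for every unit vector $X\in\fs_\C$.

We claim that every nonzero eigenvalue of $C$ is at least $n^{-3}$. Its
eigenspace is a nontrivial $\fs_\C$-module. Take a Cartan subalgebra of
$\fs_\C$ spanned by skew-Hermitian matrices. Some coroot $T$ has an eigenvector
$Y$ in this module with a nonzero integer eigenvalue. The matrix $T$ is normal,
and by the representation theory of $\mathfrak{sl}_2$ its eigenvalues on $\C^n$
are integers of absolute value less than $n$. So $\|T\|_*^2\le n^3$, and
$\langle CY,Y\rangle\ge n^{-3}\|Y\|_*^2$, as claimed.

Let $\pi$ be the orthogonal projection of $\gl_n(\R)$ onto $\fs_\R$. Its kernel
is also the complement of $\fs_\R$ for the trace form. So the kernel is an
$\fs_\R$-module, and $\pi$ is a moderate rational matrix in the standard basis.
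The operator $A=\ad P$ is self-adjoint, and $\pi A\pi=0$
by~\eqref{eqn:perp}. Using~\eqref{eqn:perp} and the claim,
\[
 \|A\pi-\pi A\|_*^2=2\sum_i\|[P,X_i]\|_*^2=2\langle CP,P\rangle
 \ge2n^{-3}\|P\|_*^2 .
\]
Write $\pi$ as a symmetric matrix $(\pi_{ab})$ in an orthonormal eigenbasis of
$A$, with eigenvalues $d_a$. The left side is
$\sum(d_a-d_b)^2\pi_{ab}^2$, a sum of $n^4$ terms. So for some $a$ and $b$,
\[
 (d_a-d_b)|\pi_{ab}|\ge n^{-4}\|P\|_* .
\]
As $|\pi_{ab}|\le1$ and $d_a-d_b\le4\|P\|_*$, it follows that
$d_a-d_b\ge n^{-4}\|P\|_*$ and $|\pi_{ab}|\ge n^{-4}/4$.

Finally, $\|X\|=\|e^AX\|_*$ for every matrix $X$. So the operator norm of $\pi$
for $\|\cdot\|$, which is moderate, equals that of $e^A\pi e^{-A}$ for
$\|\cdot\|_*$. The latter is at least
\[
 e^{d_a-d_b}|\pi_{ab}|\ge\tfrac14n^{-4}\exp(n^{-4}\|P\|_*).
\]
Hence $\exp\|P\|_*$ is moderate.
\end{proof}

We keep this inner product and the notation $\langle\,,\rangle$,
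$\|\cdot\|_*$, and $\pi$. For $g\in S$, set
\[
 \mu(g)=\min\{\|gXg^{-1}\|_*\mid 0\ne X\in\Delta\},
\]
with $\mu=\infty$ if $\fs=0$. By Proposition~\ref{prop:metric}, $1/\mu(1)$ is
at most moderate.

Kazhdan and Margulis~\cite{KM} showed that the small elements of a discrete
subgroup can be expanded simultaneously by conjugation. Gelander~\cite{Gel}
used a related deformation to bound the number of generators of a lattice. The
next proposition is a version of their argument for integer matrices, in which
the threshold does not depend on $S$ or $n$.

\begin{prop}\label{prop:connected}
If $0<\eta\le1/2$, then $\{g\in S\mid\mu(g)\ge\eta\}$ is path connected.
\end{prop}

\begin{proof}
Assume $\fs\ne0$. Fix $g\in S$, and let $\mathcal N$ be the finite set of
$X\in g\Delta g^{-1}$ with $\|X\|_*<1$. Products of elements of $\mathcal N$
lie in the discrete set $g\,\mathrm{Mat}_n(\Z)g^{-1}$, and their norms tend to
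zero with the number of factors. So all long products vanish. Hence there is an
orthonormal basis of $\R^n$ in which every element of $\mathcal N$ is strictly
upper triangular. In this basis let $Q=\mathrm{diag}(n,n-1,\dots,1)$, and put
$Y=\pi(Q)$. Then $\|Y\|_*\le n^{3/2}$. For $X\in\mathcal N$ we have
$[X,X^*]\in\fs_\R$, and so
\[
 \langle[Y,X],X\rangle=\langle Y,[X,X^*]\rangle=\langle Q,[X,X^*]\rangle
 =\sum_{i<j}(j-i)X_{ij}^2\ge\|X\|_*^2 .
\]

If $g'$ is close to $g$, every element of $g'\Delta g'^{-1}$ of norm at most
$1/2$ is the conjugate by $g'g^{-1}$ of an element of $\mathcal N$. By
continuity, for all $g'$ in a neighborhood of $g$,
\begin{equation}\label{eqn:expand}
 \langle[Y,X],X\rangle\ge\tfrac12\|X\|_*^2
 \quad\text{whenever }X\in g'\Delta g'^{-1}\text{ and }\|X\|_*\le\tfrac12 .
\end{equation}
This condition on $Y$ is convex. A partition of unity therefore gives a smooth
bounded function $Y:S\to\fs_\R$ such that $Y(g')$
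satisfies~\eqref{eqn:expand} for every $g'\in S$.

The vector field $g\mapsto Y(g)g$ is bounded for a right-invariant Riemannian
metric on $S$, so its flow $\Phi_t$ exists for all time. Let $0\ne X\in\Delta$.
By~\eqref{eqn:expand}, the derivative of $\log\|gXg^{-1}\|_*$ along the flow is
at least $1/2$ whenever $\|gXg^{-1}\|_*\le1/2$. Thus
\[
 \mu(\Phi_t(g))\ge\min\{1/2,\;e^{t/2}\mu(g)\}\qquad(t\ge0).
\]
Given two points with $\mu\ge\eta$, join them by any path in $S$. On this path
$\mu$ has a positive minimum, so for large $t$ its image under $\Phi_t$ has
$\mu\ge1/2$ throughout. This image and the flow lines of the two endpoints form
the required path.
\end{proof}

\section{Orbits of integer vectors}\label{sec:orbits}

We keep the hypotheses of Theorem~\ref{thm:B}. If $|x|$ is moderate, then so is
$\|\rho(x)v\|$.

\subsection{The real stabilizer}\label{sec:stabilizer}

Let $F$ be the identity component of the stabilizer of $v$ in $\SL_n(\R)$. Its
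Lie algebra is $\ff_\R$, where
\[
 \ff=\{X\in\gl_n(\Q)\mid\tr X=0,\ d\rho(X)v=0\}
\]
has a moderate integer basis. The unital associative algebra $\mathcal A$
generated by $\ff$ is spanned by products of fewer than $n^2$ basis elements.
Its Jacobson radical $J$ is the kernel of the trace form on $\mathcal A$. So
$\mathcal A$, $J$, and the members of the flag
\[
 \Q^n\supset J\Q^n\supset J^2\Q^n\supset\cdots\supset0
\]
all have moderate integer bases. After replacing $v$ by its image under a
moderate element of $\GL_n(\Z)$, we may assume that each member of the flag is
spanned by an initial segment of the standard basis. Then $\ff$ and $F$ consist
of block upper triangular matrices. For any such matrix $x$, let $\bar x$ be
its block diagonal part.

The algebra $\bar\ff$ acts completely reducibly on $\Q^n$, since $J$ kills each
factor of the flag. Write $\bar\ff=\fs\oplus\fz$, with $\fs$ semisimple and
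$\fz$ the center. Both have moderate integer bases, and we apply the notation
and results of Section~\ref{sec:semisimple} to $\fs$.

The map $h\mapsto\bar h$ is a homomorphism of $F$ onto the connected group
$S\exp(\fz_\R)$. \emph{Its kernel is path connected.} Indeed, if $\bar h=1$,
then $h=\exp X$ with $X$ nilpotent and $\bar X=0$. The polynomial
$t\mapsto\rho(\exp tX)v-v$ vanishes on $\Z$, so $\exp(tX)$ lies in the kernel
for all real $t$.

The unital algebra generated by $\fz$ is a product of number fields. Let
$\Q^n=\bigoplus_iV_i$ be the decomposition given by its primitive idempotents.
Each $V_i$ is $\bar\ff$-invariant and has a moderate integer basis. For the
latter, note that some integer combination of the basis of $\fz$, with
coefficients at most $n^2$, separates the at most $n$ weights of $\fz$. The
$V_i$ are the kernels of the irreducible factors of its minimal polynomial, and
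these factors have moderate coefficients. All the data of this subsection,
other than the inner product defining $\mu$, can be computed in moderate time.
The algorithm will not need that inner product.

\subsection{Reduced elements}

\begin{definition}
Let $B\ge2$. An element $h\in F$ is \emph{$B$-reduced} if $\bar h=g\exp Z$ for
some $g\in S$ and $Z\in\fz_\R$ such that $\mu(g)\ge1/B$ and
$|\tr(Z|_{V_i})|\le\log B$ for all $i$.
\end{definition}

This is a condition on the adjoint action and on a few determinants. The next
lemma shows that it controls the lattice $h\Z^n$ itself.

\begin{lem}\label{lem:thick}
If $B$ is moderate and $h$ is $B$-reduced, then $1/\lambda(h\Z^n)$ is moderate.
\end{lem}

\begin{proof}
Considering the last nonzero block of a vector shows that
$\lambda(h\Z^n)\ge\lambda(\bar h\Z^n)$, so we work with $\bar h=g\exp Z$.

Let $W\subseteq\Q^n$ be $\bar\ff$-invariant.Then $W=\bigoplus_i(W\cap V_i)$. Both $W\cap V_i$ and $V_i$ are vector spaces
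over the $i$th field, so
\[
 \tr(Z|_W)=\sum_i\frac{\dim(W\cap V_i)}{\dim V_i}\tr(Z|_{V_i}).
\]
Also $g$ has determinant $1$ on $W_\R$, because $\fs=[\fs,\fs]$. Therefore
\begin{equation}\label{eqn:covol}
 \covol\bigl(\bar h(W\cap\Z^n)\bigr)=e^{\tr(Z|_W)}\covol(W\cap\Z^n)\ge B^{-n}.
\end{equation}

Conjugation by $g$ likewise preserves volume on $\fs_\R$. So $g\Delta g^{-1}$
has moderate covolume, and by Theorem~\ref{thm:LLL} and the bound on $\mu(g)$
it has a basis of moderate norm. Now $\exp Z$ centralizes $\fs$, and $\bar h$
centralizes $\fz$. Hence $\bar\ff$ has a basis of integer matrices $X_i$ such
that $\|\bar hX_i\bar h^{-1}\|\le R$ for all $i$, with $R\ge1$ moderate.

Let $0\ne u\in\Z^n$, let $W$ be the smallest $\bar\ff$-invariant subspace
containing $u$, and let $r=\dim W$. Then $W$ has a basis of integer vectors
$X_{i_1}\cdots X_{i_l}u$ with $l<r$. Their images under $\bar h$ have norm at
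most $R^n\|\bar hu\|$. By Hadamard's inequality and~\eqref{eqn:covol},
$(R^n\|\bar hu\|)^r\ge B^{-n}$. Thus $\|\bar hu\|\ge(RB)^{-n}$.
\end{proof}

For $R\ge\|v\|$, define a labeled graph $\mathcal G(R)$. Its vertices are the
vectors $w\in\Z^k$ with $\|w\|\le R$. For each $\varepsilon\in\GL_n(\Z)$ with
$|\varepsilon|\le R$, it has an edge labeled $\varepsilon$ from $w$ to
$\rho(\varepsilon^{-1})w$, provided both are vertices. The label of a walk is
the product of the labels of its edges, in order. A walk from $v$ with label
$\delta$ ends at $\rho(\delta^{-1})v$, and its reverse has label $\delta^{-1}$.
If $R$ is moderate, then $\mathcal G(R)$ can be constructed in moderate time.

\begin{prop}\label{prop:walk}
For every moderate $B$ there is a moderate $R$ with the following property. If
$h\in F$ is $B$-reduced, $\delta\in\GL_n(\Z)$, and $|h\delta|\le B$, then
$\delta$ is the label of a walk from $v$ in $\mathcal G(R)$.
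\end{prop}

\begin{proof}
Increase $B$ so that $\mu(1)\ge1/B$, and write $\bar h=g\exp Z$ as in the
definition. By Proposition~\ref{prop:connected} there is a path $g(t)$,
$0\le t\le1$, from $1$ to $g$ on which $\mu\ge1/B$. Lift the path
$g(t)\exp(tZ)$ to a path in $F$ starting at $1$. Since the kernel of
$h\mapsto\bar h$ is path connected, we can continue to $h$ within a single
fiber. The result is a path of $B$-reduced elements from $1$ to $h$.

Choose points $1=h_0,h_1,\dots,h_l=h$ on it with $|h_{i-1}h_i^{-1}|\le2$. Each
lattice $h_i\Z^n$ has covolume $1$. By Lemma~\ref{lem:thick} and
Theorem~\ref{thm:LLL}, there are matrices $\delta_i\in\GL_n(\Z)$ with
$|h_i\delta_i|\le B'$, where $B'\ge B$ is moderate and independent of $i$. We
may take $\delta_0=1$ and $\delta_l=\delta$. Since $h_i$ fixes $v$, the integer
vectors
\[
 w_i=\rho(\delta_i^{-1})v=\rho\bigl((h_i\delta_i)^{-1}\bigr)v
\]
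have moderate norm. The integer matrices
\[
 \varepsilon_i=\delta_{i-1}^{-1}\delta_i
 =(h_{i-1}\delta_{i-1})^{-1}(h_{i-1}h_i^{-1})(h_i\delta_i)
\]
satisfy $|\varepsilon_i|\le2B'^2$. So for a suitable moderate $R$, the sequence
$w_0,\dots,w_l$ is a walk in $\mathcal G(R)$ with label
$\varepsilon_1\cdots\varepsilon_l=\delta$.
\end{proof}

We have no bound on the length of this walk, and we need none. The algorithm
will use a shortest walk with the same endpoints.

\subsection{Proof of Theorem~\ref{thm:B}}

Apply Section~\ref{sec:stabilizer} to $v'$ as well, marking the resulting
objects with primes. If $\gamma\in\GL_n(\Z)$ and $\rho(\gamma)v'=v$, then
$\gamma\ff'\gamma^{-1}=\ff$, so $\gamma$ maps the flag of $v'$ to that of $v$.
We may therefore assume that the two flags have the same block sizes; otherwise
there is no solution. Then every solution $\gamma$ is block upper triangular.
Its diagonal part $\bar\gamma\in\GL_n(\Z)$ conjugates $\fs'$ to $\fs$, and maps
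the spaces $V_i'$ to the spaces $V_i$ in some order.

Fix a moderate integer basis $X_1',\dots,X_r'$ of $\fs'$. For an integer $B_0$,
let $\mathcal X$ be the set of block upper triangular real matrices $x$ such
that, for all $i$ and $j$,
\begin{gather*}
 \det x=\pm1,\qquad\rho(x)v'=v,\\
 \|\bar xX_j'\bar x^{-1}\|\le B_0,\qquad
 1\le\covol\bigl(\bar x(V_i'\cap\Z^n)\bigr)\le B_0 .
\end{gather*}

\begin{lem}\label{lem:sample}
There are moderate $B_0$ and $B$ such that, for every $\gamma\in\GL_n(\Z)$ with
$\rho(\gamma)v'=v$,
\begin{enumerate}
\item[$(i)$] the set $\mathcal X$ meets $F\gamma$, and
\item[$(ii)$] if $h\in F$ and $h\gamma\in\mathcal X$, then $h$ is $B$-reduced.
\end{enumerate}
\end{lem}

\begin{proof}
Number the $V_i$ so that $\bar\gamma V_i'=V_i$. For $(i)$, let $\theta$ and
$\theta'$ be the Cartan involutions of $\fs_\R$ and $\fs'_\R$ given by
Proposition~\ref{prop:metric}. Conjugation by $\bar\gamma$ carries $\theta'$ to
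a Cartan involution of $\fs_\R$. So there is $g\in S$ such that conjugation by
$g\bar\gamma$ carries $\theta'$ to $\theta$. Choose $h\in F$ with $\bar h=g$,
and put $x=h\gamma$. Conjugation by $\bar x$ preserves the trace form. Hence it
is an isometry from $\fs'_\R$ to $\fs_\R$ for the squared norms
$-\tr(X\theta'(X))$ and $-\tr(X\theta(X))$. By Proposition~\ref{prop:metric},
each $\|\bar xX_j'\bar x^{-1}\|$ is moderate. Moreover, $g$ preserves volume on
$(V_i)_\R$, so $\bar x(V_i'\cap\Z^n)$ has the same covolume as $V_i\cap\Z^n$.
Thus $x\in\mathcal X$ for a suitable moderate $B_0$, which also bounds each
$\covol(V_i\cap\Z^n)$.

For $(ii)$, let $x=h\gamma\in\mathcal X$ and $\bar h=g\exp Z$. The integer
matrices $\bar\gamma X_j'\bar\gamma^{-1}$ span $\fs$. So if $0\ne X\in\Delta$,
then for some $j$,
\[
 1\le|\tr(X\cdot\bar\gamma X_j'\bar\gamma^{-1})|
 =|\tr(gXg^{-1}\cdot\bar xX_j'\bar x^{-1})|\le B_0\|gXg^{-1}\|.
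\]
Hence $1/\mu(g)$ is at most moderate. Finally,
$\exp\tr(Z|_{V_i})$ is the ratio of the covolumes of $\bar x(V_i'\cap\Z^n)$ and
$V_i\cap\Z^n$, so it lies between $1/B_0$ and $B_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
In the entries of $x$ and $x^{-1}$, the set $\mathcal X$ is defined by
$N^{O(1)}$ polynomial conditions of degree $N^{O(1)}$ with moderate
coefficients; the squared covolumes are Gram determinants. By
Theorem~\ref{thm:BPR}, we compute in moderate time a set of sample points that
meets every component of $\mathcal X$. For each sample point $x$, the number
$\log|x|$ is at most moderate. Fix a moderate $R$, to be specified below, and
do the following for each $x$.
\begin{enumerate}
\item Compute a rational matrix $x_1$ of moderate bit length with
$|x_1x^{-1}|\le2$.
\item Apply Theorem~\ref{thm:LLL} to the columns of $x_1$. Write the resulting
basis as $x_1\delta_x$, with $\delta_x\in\GL_n(\Z)$.
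\item Put $w_x=\rho(\delta_x^{-1})v'$. If $w_x$ is a vertex in the component of
$v$ in $\mathcal G(R)$, let $\varepsilon_x$ be the label of a shortest walk
from $v$ to $w_x$, and output $\gamma_x=\varepsilon_x\delta_x^{-1}$.
\end{enumerate}
A shortest walk has moderately many edges, so all these matrices have moderate
bit length and the total time is moderate. Every output is a solution, because
$\rho(\varepsilon_x^{-1})v=w_x=\rho(\delta_x^{-1})v'$.

Conversely, let $\gamma$ be any solution. The coset $F\gamma$ is a connected
component of the set $\{x\mid\det x=\pm1,\ \rho(x)v'=v\}$, which contains
$\mathcal X$. By Lemma~\ref{lem:sample}$(i)$, $F\gamma$ contains a component of
$\mathcal X$, and hence a sample point $x=h\gamma$. By
Lemma~\ref{lem:sample}$(ii)$, $h$ is $B$-reduced. Since $x\Z^n=h\Z^n$,
Lemma~\ref{lem:thick} shows that $1/\lambda(x_1\Z^n)$ is moderate. So the
columns of $x_1\delta_x$, and hence those of $x\delta_x$, have moderate norm.
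As $\det(x\delta_x)=\pm1$, it follows that $|h\gamma\delta_x|$ is moderate. By
Proposition~\ref{prop:walk}, there is a moderate $R$, independent of $\gamma$,
such that $\gamma\delta_x$ labels a walk in $\mathcal G(R)$ from $v$ to
$\rho((\gamma\delta_x)^{-1})v=w_x$. With this $R$, step (3) produces an output.
This proves $(i)$.

For $(ii)$, take $v'=v$. In the last paragraph, $\gamma\delta_x$ and
$\varepsilon_x$ label two walks from $v$ to $w_x$. So
$\gamma\gamma_x^{-1}=\gamma\delta_x\varepsilon_x^{-1}$ labels a closed walk at
$v$. Hence the stabilizer is generated by the outputs $\gamma_x$ together with
the labels of closed walks at $v$. For each $w$ in the component of $v$, let
$t_w$ be the label of a shortest walk from $v$ to $w$. The label of any closed
walk is a product of elements $t_w\varepsilon t_{w'}^{-1}$, where $\varepsilon$
labels an edge from $w$ to $w'$. These elements fix $v$ and can be listed in
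moderate time.
\end{proof}

\section{Lifting isomorphisms of Lie rings}\label{sec:lifting}

In this section, \emph{moderate} is understood with $N=n$. Let $\bar G$ be the
quotient of $G$ by its torsion subgroup. By the Mal'cev
correspondence~\cite[Chapter~6]{Segal}, $\bar G$ is a subgroup of $\exp\fg$ for
a rational nilpotent Lie algebra $\fg$ spanned by $\log\bar G$. Isomorphisms
between such groups extend uniquely to their Lie algebras. Write $\ell(x)$ for
the logarithm of the image of $x\in G$, and put $X_j=\ell(a_j)$. The span
$\fg_j$ of $\ell(G_j)$ has basis $\{X_k\mid k\in I,\ k\ge j\}$, and
$[\fg,\fg_j]\subseteq\fg_{j+1}$. The class of $G$, and of $\fg$, is at
most~$n$.

\subsection{The Mal'cev algebra}

We build $\fg$ one generator at a time. A naive estimate lets the number of
digits grow by a factor of $n$ at each step, which would make the final
algorithm doubly exponential. A weighted norm shows that this does not happen.

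\begin{lem}\label{lem:heights}
In the basis $\{X_k\mid k\in I\}$, the vectors $X_j$ and $[X_i,X_j]$ are
moderate for all $i,j\le n$. They can be computed in moderate time.
\end{lem}

\begin{proof}
Apply~\eqref{eqn:BCH} to the relations~\eqref{eqn:presentation}. In a nonzero
iterated bracket, the two innermost indices are different. So for $i<j$, the
vector $(\exp(-\ad X_i)-1)X_j$ is a linear combination of terms
\begin{equation}\label{eqn:terms}
 (\ad X_{j_1})\cdots(\ad X_{j_l})X_k\qquad(l\ge0,\ \ j_1,\dots,j_l\ge j,\ \ k>j).
\end{equation}
The coefficients lie in $D^{-1}\Z$, and their absolute values sum to at most a
moderate number $K\ge1$. For $j\notin I$ the same is true of $e_jX_j$, with all
indices greater than $j$. These expressions compute $\fg_i$ and $X_i$ from
$\fg_{i+1}$, so it suffices to prove the bound.

Put $B=2K$, and define a norm on $\fg$ by
$\|\sum_{k\in I}t_kX_k\|=\sum_k|t_k|B^{-k}$. We show by descending induction on
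$i$ that
\begin{equation}\label{eqn:induction}
 \|X_j\|\le B^{-j}\quad\text{and}\quad\|[X_j,Y]\|\le\|Y\|
 \qquad(j\ge i,\ Y\in\fg_i).
\end{equation}
Assume this for $i+1$, and let $E$ be the restriction of $\exp(-\ad X_i)$ to
$\fg_{i+1}$. If $j\in I$ and $j>i$, then~\eqref{eqn:terms} gives
$\|(E-1)X_j\|\le KB^{-j-1}=\frac12\|X_j\|$. So $E-1$ has operator norm at most
$1/2$, and $\ad X_i=-\log E$ has operator norm at most $1$ on $\fg_{i+1}$. If
$i\notin I$, then $\fg_i=\fg_{i+1}$ and $\|X_i\|\le KB^{-i-1}\le B^{-i}$. If
$i\in I$, then $\|X_i\|=B^{-i}$, and $\|[X_j,X_i]\|\le\|X_j\|\le\|X_i\|$ for
$j>i$. Since operator norms can be checked on the basis,
\eqref{eqn:induction} follows. Thus all the coordinates in question have
absolute value at most $B^n$.

To bound denominators, put $b=n!\,D\prod_{j\notin I}e_j$. For a prime $p$, run
the same induction with $B=|b|_p^{-1}$ and the norm $\max_k|t_k|_pB^{-k}$.
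Now~\eqref{eqn:terms} shows that $E-1$ has operator norm at most
$|D|_p^{-1}B^{-1}\le|n!|_p$. So each term $(E-1)^l/l$ of $\log E$, where
$l\le n$, has operator norm at most $1$. For $i\notin I$ we get
$\|X_i\|\le|e_iD|_p^{-1}B^{-i-1}\le B^{-i}$. Hence~\eqref{eqn:induction} holds
for every $p$, and all the coordinates lie in $b^{-n}\Z$.
\end{proof}

Let $\Lambda_0=\bigoplus_{k\in I}\Z X_k$. Let $\Lambda_1$ be the $\Z$-span of
the elements $D^{1-l}Y$, where $1\le l\le n$ and $Y$ is a bracket of weight $l$
in $X_1,\dots,X_n$. Then $[\Lambda_1,\Lambda_1]\subseteq D\Lambda_1$. So
by~\eqref{eqn:BCH}, $\Gamma=\exp\Lambda_1$ is a group, and it contains
$\bar G$. Let $\Lambda$ be the $\Z$-span of $\ell(G)$. By
Lemma~\ref{lem:heights}, there is a moderate integer $d$ with
\begin{equation}\label{eqn:sandwich}
 \Lambda_0\subseteq\Lambda\subseteq\Lambda_1\subseteq d^{-1}\Lambda_0 .
\end{equation}

\begin{lem}\label{lem:index}
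If $y\in\Gamma$, then $y^{d^n}\in\bar G$.
\end{lem}

\begin{proof}
The subgroups $\Gamma_j=\Gamma\cap\exp\fg_j$ form a central series of $\Gamma$,
so $\bar G\Gamma_{j+1}$ is normal in $\bar G\Gamma_j$. If $j\notin I$, then
$\Gamma_j=\Gamma_{j+1}$. If $j\in I$, the $X_j$-coordinate embeds
$\Gamma_j/\Gamma_{j+1}$ in $d^{-1}\Z$ and sends the image of $a_j$ to $1$. So
each of the $n$ factors $\bar G\Gamma_j/\bar G\Gamma_{j+1}$ has exponent
dividing $d$.
\end{proof}

Torsion is handled by a finite quotient. Let $G^m$ be the subgroup generated by
all $m$th powers. Its index is at most $m^n$.

\begin{lem}\label{lem:finite}
Let $t=\prod_{j\notin I}e_j$, and let $m$ be a moderate multiple of $t(n!)^n$.
Then $G^m$ is torsion-free, and the multiplication table of $G/G^m$ can be
computed in moderate time.
\end{lem}

\begin{proof}
We recall why, in a group of class at most $c\le n$, a product of $s$th powers
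is a $t$th power when $s=t(n!)^c$. This is clear for $c=1$. For $c\ge2$, the
Hall--Petrescu formula gives
\[
 x_1^s\cdots x_k^s=(x_1\cdots x_k)^s\,y_2^{\binom s2}\cdots y_c^{\binom sc},
\]
with each $y_i$ in the derived subgroup. Every exponent on the right is
divisible by $s/n!$. The element $x_1\cdots x_k$ and the derived subgroup
generate a group of class at most $c-1$, so induction applies.

Thus every element of $G^m$ is a $t$th power $y^t$. If it has finite order,
then so does $y$. The order of the torsion subgroup divides $t$, so $y^t=1$.

For the table, suppose we know $G/K$ for some normal subgroup $K\ge G^m$,
starting with $K=G$. If $K\ne G^m$, then $K_p=[K,G]K^pG^m$ is a proper subgroup
of $K$ for some prime $p$ dividing $m$. The Reidemeister--Schreier process
presents $K/K_p$ as a vector space over $\Z/p\Z$, spanned by the Schreier
generators of $K$. Its relations come from the conjugates of the relators by
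coset representatives, the commutators of Schreier generators with the $a_i$,
and the $m$th powers of coset representatives. This is a linear system of
moderate size, and solving it yields $G/K_p$. We reach $G^m$ after at most
$n\log_2m$ rounds.
\end{proof}

Consequently $G$ is the fiber product of $\bar G$ and $G/G^m$ over
$\bar G/\bar G^m$.

\subsection{Proof of Theorem~\ref{thm:C}}

\begin{proof}
Choose moderate integers $d$ and $m$ that satisfy~\eqref{eqn:sandwich} and
Lemma~\ref{lem:finite} for both $G$ and $H$. Set
\[
 L(G)=d\Lambda,\qquad q=md^n,
\]
and define $L(H)$ in the same way. Since
$[\Lambda,\Lambda]\subseteq\Lambda_1\subseteq d^{-1}\Lambda$, the lattice
$L(G)$ is a Lie ring. The lattice $\Lambda$ does not depend on the
presentation, which gives $(ii)$.

The vector $\ell(a_1^{t_1}\cdots a_n^{t_n})$ is a polynomial of degree at most
$n$ in $t_1,\dots,t_n$. By Newton interpolation, its values on
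$\{0,\dots,n\}^n$ span $\Lambda$. So $\Lambda$ can be computed in moderate
time. By~\eqref{eqn:sandwich} it has a moderate basis, and
Lemma~\ref{lem:heights} gives $(i)$.

For $(iii)$, let $\gamma\in\Aut(L(G))$ be congruent to $1$ modulo $q$. It acts
on $\fg$ and on $\exp\fg$. If $x=\exp X\in\bar G$, then $\gamma X=X+qY$ with
$Y\in\Lambda$. Expand
\[
 \log\bigl(x^{-1}\gamma(x)\bigr)=\log(e^{-X}e^{X+qY})
\]
by~\eqref{eqn:BCH}. The linear term is $qY$. Every nonzero iterated bracket has
innermost bracket $\pm q[X,Y]$, so it lies in $qD\Lambda_1$. Hence the sum lies
in $q\Lambda_1$; that is, $x^{-1}\gamma(x)=y^q$ for some $y\in\Gamma$. By
Lemma~\ref{lem:index}, $x^{-1}\gamma(x)\in\bar G^m$. The same holds for
$\gamma^{-1}$. So $\gamma$ restricts to an automorphism of $\bar G$ that is
trivial on $\bar G/\bar G^m$. Together with the identity of $G/G^m$, it defines
an automorphism of the fiber product $G$.
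\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}

\begin{lem}\label{lem:lifts}
Given an isomorphism $\gamma:L(G)\to L(H)$ of moderate bit length, all
isomorphisms $G\to H$ that induce $\gamma$ can be listed in moderate time.
\end{lem}

\begin{proof}
First let $Y\in\fg$ have moderate bit length. We list the normal forms
$x=a_1^{t_1}\cdots a_n^{t_n}$ with $\ell(x)=Y$. Try all of the at most $M^n$
choices of the exponents $0\le t_j<e_j$ with $j\notin I$. For $j\in I$, the
exponent $t_j$ must be the $X_j$-coordinate of
\[
 \log(e^{-t_{j-1}X_{j-1}}\cdots e^{-t_1X_1}e^Y).
\]
Keep the result if all $t_j$ are integers and $\ell(x)=Y$. Each of the $n$
steps multiplies the bit length by $n^{O(1)}$ and adds a moderate amount, so
the time is moderate. The same procedure works in $H$.

A lift of $\gamma$ must send $a_i$ to an element $x_i\in H$ with
$\ell(x_i)=\gamma X_i$. We list the at most $M^{n^2}$ such tuples
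$(x_1,\dots,x_n)$. Each satisfies the relations of $G$ in $\bar H$, because
$\gamma$ is a Lie homomorphism. By Lemma~\ref{lem:finite}, it defines a
homomorphism exactly when it satisfies them in $H/H^m$, which we check from the
table. In the same way, list the homomorphisms $H\to G$ that induce
$\gamma^{-1}$ on the Mal'cev algebras. Two maps from these lists are mutually
inverse exactly when they induce mutually inverse maps between $G/G^m$ and
$H/H^m$. We check this for every pair.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Compute $L(G)$, $L(H)$, and $q$ by Theorem~\ref{thm:C}. If the two ranks
differ, then $G\not\cong H$. If both are $0$, Lemma~\ref{lem:lifts} lists all
isomorphisms and automorphisms. Otherwise, apply Theorem~\ref{thm:B} to the two
vectors of structure constants, with $N=O(n^3)$ and $M$ replaced by a moderate
number. In moderate time we obtain generators for $A=\Aut(L(G))$, and an
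isomorphism $\gamma_0:L(G)\to L(H)$ if there is one. If there is none, then
$G\not\cong H$.

The congruence subgroup $A(q)$ has index at most $q^{n^2}$ in $A$. A
breadth-first search modulo $q$ gives a transversal $\mathcal T$ containing
$1$, and Schreier generators for $A(q)$. All of these are words of moderate
length in the generators, so they have moderate bit length. By
Theorem~\ref{thm:C}, $G\cong H$ if and only if $\gamma_0\tau$ lifts for some
$\tau\in\mathcal T$. Lemma~\ref{lem:lifts} decides this and finds a lift.

The image of $\Aut(G)$ in $A$ contains $A(q)$. So it is generated by the
Schreier generators and the elements of $\mathcal T$ that lift. The kernel
consists of the lifts of $1$. Hence all lifts of all these elements generate
$\Aut(G)$, and Lemma~\ref{lem:lifts} lists them.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fixed}]
Let $s$ be the total length of the relators. For fixed $c$ and $d$, Myasnikov
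and Wei\ss~\cite{MW} convert such a presentation, in polynomial time, into a
consistent nilpotent presentation on the basic commutators of weight at most
$c$, with exponents of size $s^{O(1)}$. Now apply Theorem~\ref{thm:A} with $n$
bounded and $M=s^{O(1)}$.
\end{proof}

\section{Examples}\label{sec:examples}

The first example shows why we did not use the graded Lie ring of the lower
central series. The second proves Theorem~\ref{thm:D}.

\begin{ex}\label{ex:graded}
Let $G$ have generators $x,y,u_1,\dots,u_4,z,w$ and relations
\[
 [y,x]=z,\qquad[z,x]=[u_2,u_1]=[u_4,u_3]=w,
\]
with all other pairs of generators commuting. In the graded Lie ring of the
lower central series, $w$ has degree $3$, so the $u_i$ span an abelian direct
summand in degree $1$. Thus $\GL_4(\Z)$ acts on this ring by graded
automorphisms that fix $x$ and $y$. A lift of such an automorphism fixes $w$,
and hence preserves the commutator form on the $u_i$. So only symplectic
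matrices lift. They have infinite index in $\GL_4(\Z)$, and the analogue of
Theorem~\ref{thm:C}$(iii)$ fails for every $q$.
\end{ex}

\begin{ex}\label{ex:large}
We use the large units in orders of $5$-power conductor, as
Lagarias~\cite{L} did for the negative Pell equation. Let
$\varphi=(1+\sqrt5)/2$, $\mathcal O=\Z[\varphi]$, and $K=\Q(\varphi)$. Write
$a=a^{(1)}+a^{(2)}\varphi$ for $a\in\mathcal O$. For a subgroup $U$ of finite
index in $\mathcal O$, let $G_U$ be the set
$U\times\mathcal O\times\mathcal O\times\Z$ with the product
\[
 (a,b,c,z)(a',b',c',z')=(a+a',\ b+b',\ c+c'+ab',\ z+z'+a^{(1)}a'^{(2)}).
\]
This is a torsion-free group of class $2$ and Hirsch length $7$. Its center is
given by $a=b=0$, and its commutator map is
\[
 \bigl((a,b),(a',b')\bigr)\mapsto
 \bigl(ab'-a'b,\ a^{(1)}a'^{(2)}-a^{(2)}a'^{(1)}\bigr).
\]

Fix $k\ge1$, and put $j=(5^k-1)/2$, $U=\Z+5^k\mathcal O$, and $V=\varphi^jU$.
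Both $U$ and $V$ have index $5^k$ in $\mathcal O$, so they have bases with
coordinates between $0$ and $5^k$. For $U$ we take $1$ and $5^k\varphi$. These
bases give presentations of $G_U$ and $G_V$ on seven generators with
$M=O(5^k)$. Multiplying $a$ and $c$ by $\varphi^j$, and $z$ by $(-1)^j$,
identifies the two commutator maps. Since each group is presented by its
commutator map, $G_U\cong G_V$.

Now take any isomorphism $G_U\to G_V$. The commutators of $(a,b,c,z)$ with the
whole group generate a subgroup of rank $3$ if $a\ne0$, and of rank at most $2$
if $a=0$. So the isomorphism preserves the subgroup $\{a=0\}$. It therefore
induces $\Q$-linear bijections $\alpha,\beta,\kappa$ of $K$, on the coordinates
$a,b,c$ respectively, such that
\[
 \alpha(U)=V,\qquad\kappa(ab)=\alpha(a)\beta(b).
\]
Setting $a=1$ or $b=1$ shows that $\alpha/\alpha(1)$ is a field automorphism of
$K$. It preserves $U$, so $\alpha(1)U=\varphi^jU$. Hence
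$\alpha(1)\varphi^{-j}$ is a unit of the ring $U$.

The units of $\mathcal O$ are $\pm\varphi^i=\pm(F_{i-1}+F_i\varphi)$, where
$F_i$ is the $i$th Fibonacci number. Moreover, $5^k$ divides $F_i$ exactly when
it divides $i$. Thus $\alpha(1)=\pm\varphi^i$ with $i\equiv j\pmod{5^k}$, and
so $|i|\ge j$. The first two exponents in the image of $a_1=(1,0,0,0)$ are the
coordinates of $\alpha(1)$ in the chosen basis of $V$. One of them has absolute
value at least $F_j/(2\cdot5^k)$, a number with $\Omega(5^k)$ binary digits.
This proves Theorem~\ref{thm:D}.\qed
\end{ex}

\end{document}
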